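\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathbb O}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\calV}{\mathcal V}
\newcommand{\calT}{\mathcal T}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Herm}{\operatorname{Herm}}
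\newcommand{\inner}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Normal Curvature Rigidity and Cubic Minimal Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Gromov's normal curvature problem in the Euclidean unit ball is governed, at the value $\sqrt{3/2}$, by Hsiang's cubic minimal cones. Let $\Sigma^m$ be closed, $m\ge3$. Suppose that $\Sigma$ is not simply connected, or has nonzero mod $2$ cohomology in a degree between $1$ and $(m-3)/2$. Then every immersion $F$ of $\Sigma$ into the unit ball has maximal normal curvature
\[
        \kappa(F)\ge\sqrt{3/2},
\]
and equality holds exactly when $F$ covers the set where a Hsiang cubic attains its maximum on the unit sphere. With no topological assumption, we prove that a closed submanifold of the unit ball of dimension at least three and reach at least $\sqrt{2/3}$ is a topological sphere, a manifold like a projective plane, or such a maximum set. These sets include the Veronese projective three-spaces, the sphere bundles of Clifford systems, $SU(3)$ and $E_6/F_4$. The proof finds a regular tetrahedron in $\Sigma$ by topology and recovers the cubic from it.
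\end{abstract}
\maketitle
\tableofcontents

%============================================================
\section{Introduction}
%============================================================

Gromov asked how little a closed manifold can bend inside a Euclidean unit ball \cite{Gromov}. Let $\Sigma^m$ be closed and connected, and let
\[
        F:\Sigma^m\looparrowright\overline B^N(1)\subset\RR^N
\]
be a smooth immersion with second fundamental form $A$. The quantity to be minimized is the maximal normal curvature
\[
        \kappa(F)=\max_{|v|=1}|A(v,v)| .
\]

Petrunin proved that $\kappa(F)\le\sqrt{4/3}$ leaves only topological spheres and the four Veronese planes \cite{PetruninVeronese}. The next value known to be a minimum is $\sqrt{3/2}$, and it has appeared for several unrelated manifolds. It is the minimum for $T^2$ \cite{PetruninTori} and for $S^n\times S^1$ \cite{ChodoshLi}. Chow and Wan proved that the Veronese embeddings of $\CP^n$ and $\HP^n$ are optimal among immersions with a harmonic fundamental form \cite{ChowWan}; their constant for $n=3$ is again $\sqrt{3/2}$. Using Ricci flow with surgery, they then showed that $S^3$, $\RP^3$ and $S^2\times S^1$ are the only orientable three-manifolds with $\kappa(F)\le\sqrt{3/2}$ \cite{ChowWanThree}.

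In this paper we find the common source of these examples and prove a rigidity theorem at $\sqrt{3/2}$ in every dimension $m\ge3$ and every codimension. No geometric structure on $\Sigma$ is assumed. The extremal immersions come from the cubic forms that Hsiang singled out in 1967 because their zero sets are minimal cones \cite{Hsiang}.

\begin{definition}\
\begin{enumerate}[label=(\roman*)]
\item A Hsiang cubic is a nonzero cubic form $f$ on a Euclidean space such that
\[
        \Delta f=0,\qquad D^2f(Df,Df)=\lambda|x|^2f
\]
for a constant $\lambda$. Its crest is the set where the restriction of $f$ to the unit sphere attains its maximum.
\item A double normal of an embedded submanifold is a chord that is normal at both ends. The submanifold has reach at least $r$ if $|(y-x)^\perp|\le|y-x|^2/2r$ for all of its points $x,y$, where $\perp$ is taken at $x$. Equivalently, its open normal tube of radius $r$ is embedded \cite{Federer}.
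\item A closed manifold is like a projective plane if it is simply connected and its total integral homology is $\ZZ^3$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
Let $\Sigma^m$ be closed and connected, $m\ge3$, and let $F:\Sigma\looparrowright\overline B^N(1)$ be an immersion. Assume one of the following.
\begin{enumerate}[label=(\roman*)]
\item $\Sigma$ is not simply connected.
\item $H^q(\Sigma;\ZZ_2)\ne0$ for some $q\ge1$ such that $m\ge2q+3$, or such that $m=2q+2$ and $q$ is even.
\item $\Sigma$ is neither homeomorphic to a sphere nor like a projective plane, and $F$ is an embedding with no double normal shorter than $2\sqrt{2/3}$.
\end{enumerate}
Then
\[
        \kappa(F)\ge\sqrt{3/2}.
\]
Equality holds if and only if $F$ is a covering map onto the crest of a Hsiang cubic on a linear subspace of $\RR^N$. In that case, if $\Sigma$ is simply connected, then $F$ is an embedding. If it is not, then up to congruence $F$ is the Veronese embedding of $\RP^3$ or covers
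\begin{equation}\label{eq:cylinder}
        \Bigl\{\tfrac1{\sqrt3}\bigl(e^{2i\tau},\sqrt2\,e^{i\tau}u\bigr):
        \tau\in\RR,\ u\in S^{m-1}\subset\RR^m\Bigr\}\subset\CC\oplus\CC^m .
\end{equation}
\end{theorem}

\begin{remark}
By Tkachev's work, a Hsiang cubic either comes from a Clifford system or has at most $72$ variables \cite{Tkachev}, \cite[Ch.~6]{NTV}. So for $m\ge72$ the extremal immersions cover the explicit sphere bundles over spheres described in Section~\ref{sec:models}.
\end{remark}

\begin{remark}
The condition on double normals in (iii) is needed only for simply connected manifolds not covered by (ii), such as $S^2\times S^2$ and $SU(3)$. We do not remove it here. Parts (i) and (ii) concern arbitrary immersions.
\end{remark}

\begin{corollary}\label{cor:reach}
A closed connected submanifold of $\overline B^N(1)$ of dimension at least three and reach at least $\sqrt{2/3}$ is homeomorphic to a sphere, is like a projective plane, or is the crest of a Hsiang cubic. Conversely, every crest is a closed submanifold of reach at least $\sqrt{2/3}$.
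\end{corollary}

\begin{proof}
Reach at least $r$ implies that $\kappa\le1/r$ and that all double normals have length at least $2r$. Apply Theorem~\ref{thm:main}(iii). The converse is Proposition~\ref{prop:crest}.
\end{proof}

\begin{corollary}\label{cor:values}
For each of $\CP^3$, $\HP^3$, $SU(6)/Sp(3)$ and $E_6/F_4$, the minimum of $\kappa$ over all immersions into unit balls is $\sqrt{3/2}$. For $\CP^3$ and $\HP^3$ the only minimizer is the Veronese embedding.
\end{corollary}

\begin{proof}
These manifolds are crests by Section~\ref{sec:models}. They satisfy (ii) with $(m,q)=(6,2)$, $(12,4)$, $(14,5)$ and $(26,9)$. Uniqueness is proved at the end of Section~\ref{sec:rigidity}.
\end{proof}

\subsection{The tetrahedron mechanism}
Rescale so that $\kappa\le1$ and the ball has radius $\sqrt{3/2}$. This is the circumradius of a regular tetrahedron with side $2$. The ends of a geodesic of length $\pi$ are at least $2$ apart. Hence four points of $\Sigma$ at mutual distance $\pi$ form an inscribed regular tetrahedron, and the geodesics joining them are semicircles of radius one. Petrunin uses triangles in the same way in \cite{PetruninVeronese}. Triangles can be found by connectedness. To find tetrahedra we use a Borsuk--Ulam argument and cup products.

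\subsection{Rigidity from a tetrahedron}
At a vertex, the three chords are normal, and their shape operators add up to $4$. Each has spectrum in $[2/3,1]\cup\{2\}$. These two facts determine the operators, and show that the tetrahedron can be moved in every direction. Two opposite edges lie in round spheres with centers $\pm z$, parallel to subspaces $V$ and $V'$. We prove that all of $\Sigma$ lies in the quadric
\[
        |\Pi_Vp|^2-|\Pi_{V'}p|^2=2\inner zp,
\]
where $\Pi$ denotes orthogonal projection. These quadrics turn out to be the components of one equation $p^2=p$ in a commutative algebra, and the cubic form of that algebra solves Hsiang's equation.

\subsection{Organization}
Section~\ref{sec:models} describes the crests and bounds their reach. Section~\ref{sec:algebra} contains the local analysis of a tetrahedron. Section~\ref{sec:estimate} produces tetrahedra and proves the lower bound. Section~\ref{sec:rigidity} constructs the cubic.

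%============================================================
\section{The cubic models in the Euclidean ball}\label{sec:models}
%============================================================

A cubic form $f$ on a Euclidean space $\calV$ defines a commutative product by $\inner{xy}{w}=D^3f(x,y,w)$. Then $f=\frac16\inner{x^2}{x}$ and $Df=\frac12x^2$, and $f$ is harmonic exactly when all multiplication operators are trace-free. For a Hsiang cubic, evaluation on the crest shows that $\lambda>0$, so we may scale $f$ to have $\lambda=1$. The second equation in the definition then reads
\begin{equation}\label{eq:hsiang}
        \inner{x^3}{x^2}=\tfrac23|x|^2\inner{x^2}{x}.
\end{equation}

The length and the spectrum of the idempotents of such an algebra are known \cite[Ch.~6]{NTV}, and so is the fact that they form a manifold \cite{FoxTkachev}. We include the short proofs, since the reach bound comes from the same computation.

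\begin{proposition}\label{prop:crest}
If $f\ne0$ satisfies \eqref{eq:hsiang}, then the set of nonzero idempotents is $\sqrt{3/2}$ times the crest. It is a closed submanifold of reach at least $1$.
\end{proposition}

\begin{proof}
The gradient of \eqref{eq:hsiang} is
\begin{equation}\label{eq:gradient}
        4xx^3+x^2x^2=\tfrac43\inner{x^2}{x}x+2|x|^2x^2 .
\end{equation}
At a nonzero idempotent $c$ this gives $|c|^2=3/2$. Critical points of $f$ on the unit sphere with $f>0$ are exactly the normalized idempotents. They all have the same value, so they form the crest.

Let $\ell$ be multiplication by $c$. Linearizing \eqref{eq:gradient} at $c$ gives $(\ell+1)(4\ell^2-1)=0$ on $c^\perp$. Put $T=\ker(\ell-\frac12)$. By the implicit function theorem, the points $x$ near $c$ with $e:=x^2-x\in T$ form a submanifold tangent to $T$. Substituting $x^2=x+e$ in \eqref{eq:gradient} shows that
\[
        (5-2|x|^2)e+6xe+4x(xe)+e^2=6e+o(|e|)
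\]
is a multiple of $x$. Since $e\perp c$, we get $e=0$ near $c$. Thus the idempotents form a submanifold with tangent space $T$.

Write another nonzero idempotent as $c'=\beta c+a+b+t$, where $\ell a=-a$, $\ell b=-b/2$ and $t\in T$. Eliminating $|t|^2$ from $|c'|^2=3/2$ and $\inner{\ell c'}{c'}=\inner{c}{c'}$ gives
\[
        3|a|^2+2|b|^2=\tfrac32(1-\beta)^2 .
\]
Since $|c'-c|^2=3(1-\beta)$, we conclude that
\[
        |(c'-c)^\perp|^2=\tfrac32(1-\beta)^2+|a|^2+|b|^2
        \le\tfrac94(1-\beta)^2=\tfrac14|c'-c|^4 .\qedhere
\]
\end{proof}

The following are Hsiang cubics \cite{Hsiang}, \cite[Ch.~6]{NTV}. Their crests are found by maximizing in terms of eigenvalues, singular values or norms.
\begin{center}\small
\begin{tabular}{lll}
\toprule
Space & Cubic & Crest\\
\midrule
$\Herm_0(3,\mathbb F)$, $\mathbb F=\RR,\CC,\HH,\OO$ & $\tr X^3$ & Veronese $\mathbb FP^2$\\
$\Herm_0(4,\mathbb F)$, $\mathbb F=\RR,\CC,\HH$ & $\tr X^3$ & Veronese $\mathbb FP^3$\\
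$\Herm(3,\mathbb F)\otimes\CC$, $\mathbb F=\RR,\CC$ & $\operatorname{Re}\det X$ & $SU(3)/SO(3)$, $SU(3)$\\
$\Herm(3,\mathbb F)\otimes\CC$, $\mathbb F=\HH,\OO$ & $\operatorname{Re}\det X$ & $SU(6)/Sp(3)$, $E_6/F_4$\\
$(\operatorname{Im}\OO)^3$ & $\operatorname{Re}(w_1w_2w_3)$ & Stiefel manifold $V_2(\RR^7)$\\
$\RR^{k+1}\oplus\RR^{2l}$ & $\inner{C_\zeta w}{w}$ & an $S^{l-1}$-bundle over $S^k$\\
\bottomrule
\end{tabular}
\end{center}
In the last row, $\zeta\mapsto C_\zeta$ is a Clifford system: a linear map into symmetric matrices with $C_\zeta^2=|\zeta|^2$. The crest is
\[
        \bigl\{(\zeta,w):|\zeta|^2=\tfrac13,\ |w|^2=\tfrac23,\ C_\zeta w=|\zeta|w\bigr\}.
\]
For the Clifford cubic $\operatorname{Re}(\bar\zeta\sum_j w_j^2)$ on $\CC\oplus\CC^m$ this is \eqref{eq:cylinder}, the image of the immersion of $S^{m-1}\times S^1$ in \cite{ChodoshLi}.

%============================================================
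\section{The algebra of a tetrahedron}\label{sec:algebra}
%============================================================

From now on we rescale. Thus $\Sigma^m$ is connected and complete, $m\ge3$, and
\begin{equation}\label{eq:standing}
        |F|^2\le\tfrac32,\qquad |A(v,v)|\le|v|^2 .
\end{equation}
We allow $\Sigma$ to be noncompact so that we can pass to covers. In linear expressions we write $x$ for $F(x)$, and we regard the tangent and normal spaces $T_x,N_x$ as subspaces of $\RR^N$. The intrinsic distance is $\dist$. A \emph{semicircle} is a geodesic of length $\pi$ whose image is half of a circle of radius one.

\subsection{Tight pairs}

The first lemma collects standard estimates of bow lemma type; compare \cite{PetruninVeronese}.

\begin{lemma}\label{lem:bow}
Let $\gamma:[0,L]\to\Sigma$ be a unit-speed geodesic, and let $c=\gamma(L)-\gamma(0)$.
\begin{enumerate}[label=(\alph*)]
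\item If $L\le2\pi$, then $|c|\ge2\sin(L/2)$. If $L=\pi$ and $|c|=2$, then $\gamma$ is a semicircle.
\item If $L\le\pi$, then $\inner c{\gamma'(L)}\ge\sin L$ and $\inner c{\gamma'(L)}^2\ge|c|^2(1-|c|^2/4)$.
\item The injectivity radius of $\Sigma$ is at least $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The angle between $\gamma'(s)$ and $\gamma'(t)$ is at most $|s-t|$. Pairing $c=\int\gamma'$ with $\gamma'(L/2)$ gives the inequality in (a). In the case of equality, $\gamma'$ runs along a great circle at unit speed. Pairing with $\gamma'(L)$ gives the first part of (b).

For the second part, regard $c$ as a function of $L$. Put $\alpha=\inner c{\gamma'}\ge0$ and $\beta=|c-\alpha\gamma'|$. Then $(\beta^2)'=-2\alpha\inner c{\gamma''}\le2\alpha\beta$. Hence $\beta\le\int\alpha=|c|^2/2$, and $\alpha^2=|c|^2-\beta^2$ gives the claim.

By the Gauss equation $\sec\le1$, and by (a) geodesic loops have length at least $2\pi$. So (c) follows from Klingenberg's lemma.
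\end{proof}

We sometimes have the additional property
\begin{equation}\label{eq:star}
        |x-y|<2\quad\Longrightarrow\quad\dist(x,y)<\pi .\tag{$*$}
\end{equation}
Call a pair $(x,y)$ \emph{tight} if $|x-y|=2$ and $\dist(x,y)=\pi$. When \eqref{eq:star} holds for all pairs, we also allow $\dist(x,y)>\pi$. The chord of a tight pair is normal at both ends: either the points are joined by a semicircle, or the pair is a local minimum of $|x-y|$. For a tight pair define $P_{xy}:T_x\to T_x$ and $E_{xy}\subset T_x$ by
\[
        \inner{P_{xy}\xi}{\eta}=\inner{A(\xi,\eta)}{y-x},\qquad E_{xy}=\ker(P_{xy}-2).
\]
By \eqref{eq:standing}, $P_{xy}\le2$. The initial velocity of a semicircle from $x$ to $y$ therefore lies in $E_{xy}$.

\begin{lemma}\label{lem:tight}
Let $(x,y)$ be tight.
\begin{enumerate}[label=(\alph*)]
\item $P_{xy}$ has no eigenvalue in $(1,2)$, and $\ker(P_{xy}-1)\perp T_y$.
\item $E_{xy}=E_{yx}$ is spanned by the initial velocities of the semicircles from $x$ to $y$. If $\dim E_{xy}\ge2$, or if \eqref{eq:star} holds, every unit vector of $E_{xy}$ is such a velocity.
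\item If $y(s)$ is a path from $y$ with $|y(s)-x|=2$ and $y(s)-x\in N_x$, then every pair $(x,y(s))$ is tight.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $x_s=\exp_x(s\xi)$ and $y_s=\exp_y(s\eta)$. Then $|x_s-y_s|^2=4-s^2h(\xi,\eta)+o(s^2)$, where
\[
        h(\xi,\eta)=\inner{(P_{xy}-1)\xi}{\xi}+\inner{(P_{yx}-1)\eta}{\eta}+2\inner\xi\eta .
\]
The part of $y_s-x_s$ tangent at $x_s$ is $s\bigl((P_{xy}-1)\xi+\Pi_{T_x}\eta\bigr)+o(s)$. We claim that
\begin{equation}\label{eq:second-order}
        \bigl|(P_{xy}-1)\xi+\Pi_{T_x}\eta\bigr|^2\ge h(\xi,\eta).
\end{equation}
We may assume $h(\xi,\eta)>0$. By Lemma~\ref{lem:bow}(b) it suffices to have $\dist(x_s,y_s)<\pi$ for small $s>0$. This is clear under \eqref{eq:star}. Otherwise, let $v$ be the initial velocity of a semicircle from $x$ to $y$. After changing the sign of $(\xi,\eta)$ if necessary, we can join it to $(v,0)$ within $\{h>0\}$. For small $s$, the corresponding pairs have chord less than $2$, so their distance never equals $\pi$. At $(v,0)$ the distance is $\pi-s$. This proves \eqref{eq:second-order}.

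With $\eta=0$, \eqref{eq:second-order} gives $(P_{xy}-1)^2\ge P_{xy}-1$, which is the spectral gap. If $P_{xy}\xi=\xi$, replace $\xi$ by $t\xi$ and let $t\to\pm\infty$. This gives $\inner\xi\eta=0$.

(b) Suppose that $\dim E_{xy}\ge2$ or that \eqref{eq:star} holds. Let $\xi\in E_{xy}$ be a unit vector and take $\eta=0$. As above, $\dist(x_s,y)<\pi$; no change of sign is needed, because in the first case the unit sphere of $E_{xy}$ is connected. Let $v_s$ be the final velocity of the minimizing geodesic from $y$ to $x_s$. Lemma~\ref{lem:bow}(b) gives $\inner{x_s-y}{v_s}\ge s+o(s)$, while the tangential part of $x_s-y$ is $-s\xi+o(s)$. Hence $v_s\to-\xi$. In the limit, the geodesic from $x$ with velocity $\xi$ reaches $y$ at a time $L\le\pi$. The chord is normal, so $L=\pi$ and the geodesic is a semicircle.

In the remaining case $E_{xy}$ is the line spanned by $v$. Finally, the two end velocities of a semicircle are opposite, so $E_{xy}=E_{yx}$.

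(c) Lemma~\ref{lem:bow}(b) gives $\dist(x,y(s))\ge\pi$, which suffices under \eqref{eq:star}. In general the set of $s$ where equality holds is closed. To see that it is open, let $\gamma$ be a semicircle from $x$ to $y(s_0)$ and fix a small $\varepsilon>0$. For $s$ near $s_0$, the function $|\gamma(t)-y(s)|^2$ has value $4$ and derivative $0$ at $t=0$, and it is strictly concave on $[0,\varepsilon]$. So $\dist(\gamma(t),y(s))\ne\pi$ for $0<t\le\varepsilon$. This distance is less than $\pi$ at $t=\varepsilon$, hence at most $\pi$ at $t=0$.
\end{proof}

By the spectral gap, $\dim E_{xy}$ is locally constant on the set of tight pairs. Suppose that $E_{xy}\neq0$ and that the last assertion of (b) applies. Then the semicircles from $x$ to $y$ sweep out a sphere $S(x,y)\subset\Sigma$, which $F$ maps bijectively onto a round sphere of radius one and center $z=(x+y)/2$. At each point $p$ of it, $z-p$ is the acceleration of a geodesic and hence is normal. So $S(x,y)$ is totally geodesic. Its antipodal pairs are tight and determine the same sphere.

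\subsection{The shape operators at a vertex}

A \emph{tetrahedron} is a quadruple $(x_1,x_2,x_3,x_4)$ of pairwise tight points. For any four points,
\begin{equation}\label{eq:variance}
        \sum_{i<j}|x_i-x_j|^2=4\sum_i|x_i|^2-\Bigl|\sum_ix_i\Bigr|^2\le24 .
\end{equation}
So if all six chords are at least $2$, then they equal $2$, $|x_i|^2=3/2$, and $\sum x_i=0$. In particular, four points at mutual distance $\pi$ form a tetrahedron.

In the rest of this section we assume that $|F|^2\equiv3/2$. We write $T_i,P_{ij},E_{ij}$ for the objects attached to a tetrahedron, and put $e_{ij}=\dim E_{ij}$. A \emph{relation} at $x_1$ is a triple of vectors $v_a\in E_{1a}$, $a=2,3,4$, with $v_2+v_3+v_4=0$. Let $n_1$ be the dimension of the space of relations, and let $R_1\subset T_1$ be the span of their entries. Put
\[
        D_{1a}=E_{1a}\cap R_1^\perp,\qquad W_{1a}=\ker\bigl(P_{1a}-\tfrac23\bigr),
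\]
and use the same notation at the other vertices.

\begin{proposition}\label{prop:vertex}
A nonzero relation consists of three vectors of equal length at angles $2\pi/3$. We call their span a hexagonal plane. There are orthogonal decompositions
\[
        T_1=R_1\oplus D_{12}\oplus D_{13}\oplus D_{14},\qquad
        R_1=(E_{1a}\cap R_1)\oplus W_{1a}.
\]
The maps sending a relation to $v_2$ and to $v_3-v_4$ are isomorphisms onto $E_{12}\cap R_1$ and $W_{12}$, respectively. Moreover, $\ker(P_{12}-1)=D_{13}\oplus D_{14}$.
\end{proposition}

\begin{proof}
The shape operator of the normal vector $-x_1$ is the identity, and $\sum_a(x_a-x_1)=-4x_1$. Hence $\sum_aP_{1a}=4$. The normal vector $-x_a-\frac53x_1$ has length $2$ and shape operator $\frac83-P_{1a}$, so $P_{1a}\ge\frac23$. By the spectral gap, $P_{1a}\le1+\Pi_{E_{1a}}$. Therefore
\[
        G:=\sum_a\Pi_{E_{1a}}\ge1\quad\text{on }T_1 .
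\]
In particular the spaces $E_{1a}$ span $T_1$, and
\begin{equation}\label{eq:count}
        \tr G=e_{12}+e_{13}+e_{14}=m+n_1 .
\end{equation}

A vector in two of the spaces $E_{1a}$ is annihilated by the third operator, so it vanishes. Thus a relation is determined by any one entry, and a nonzero relation spans a plane $\sigma$. Each trace $\tr_\sigma P_{1a}$ is at least $2+\frac23$, and the three traces add up to $8$. So equality holds, and the line in $\sigma$ orthogonal to $v_a$ lies in $W_{1a}$. On $\sigma$ we get $4=\sum_aP_{1a}=2+\frac43G$, that is, $G=\frac32$. The three lines $\RR v_a$ therefore meet at angles $\pi/3$, which proves the first assertion.

It follows that $R_1$ has dimension $2n_1$, is invariant under each $P_{1a}$, and satisfies $G|_{R_1}=\frac32$. By \eqref{eq:count}, the trace of $G$ on $R_1^\perp$ is $m-2n_1=\dim R_1^\perp$. Hence $G=1$ there. So the $D_{1a}$ decompose $R_1^\perp$ orthogonally, and $P_{1a}=1+\Pi_{E_{1a}}$ on $R_1^\perp$. The remaining assertions follow.
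\end{proof}

\begin{lemma}\label{lem:type}
Let $\gamma$ be a semicircle from $x_1$ to $x_2$ with initial velocity in $D_{12}$. Then every point of $\gamma$ forms tight pairs with $x_3$ and $x_4$.

The number $n=n_i$ does not depend on $i$. The numbers $d_{ij}=\dim D_{ij}=e_{ij}-n$ agree on opposite edges, and $(d_{12},d_{13},d_{14})$ is a permutation of $(d,d,d)$ or $(d,0,0)$ for some $d$. All $e_{ij}$ are positive, so the vertices are at mutual distance $\pi$.
\end{lemma}

\begin{proof}
The velocity $v$ lies in $\ker(P_{13}-1)$, so it is normal at $x_3$ by Lemma~\ref{lem:tight}(a). All $x_i$ are normal at $x_1$ and at $x_3$. Hence $\gamma(s)-x_3$ is normal at $x_3$ and has length $2$. Lemma~\ref{lem:tight}(c) gives the first assertion.

Suppose $D_{12}\ne0$. Then such a $\gamma$ exists by Lemma~\ref{lem:tight}(b), so $e_{13}=e_{23}$ and $e_{14}=e_{24}$. By \eqref{eq:count}, $n_1=n_2$. If instead $D_{12}=D_{21}=0$, then $n_1=e_{12}=n_2$. So $n_i$ is constant, and the four equations \eqref{eq:count} show that $e_{ij}$ agrees on opposite edges. Thus $d_{12}>0$ implies $d_{13}=d_{14}$, which leaves the two listed patterns.

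If some $e_{ij}$ vanishes, then $n=0$ and, after relabeling, $e_{12}=m$. Then $\Sigma=S(x_1,x_2)$, which has only one point at chord distance $2$ from $x_1$. This is a contradiction.
\end{proof}

We also need the following form of the Gauss equation; compare \cite{PetruninTori,ChodoshLi}.

\begin{lemma}\label{lem:sec}
$\Sigma$ has nonnegative sectional curvature. If orthonormal vectors $v,w\in T_x$ span a plane of curvature zero, then $A(v,v)+A(w,w)=-\frac43x$ and $|A(w,w)|=1$.
\end{lemma}

\begin{proof}
On the unit circle of the plane, $A(\xi,\xi)=H+a\cos2\theta+b\sin2\theta$. Since $\inner Hx=-1$, we have $|H|^2\ge\frac23$, with equality only for $H=-\frac23x$. The curvature is
\[
        |H|^2-|a|^2-|b|^2=3|H|^2-\frac1\pi\int_0^{2\pi}|A(\xi,\xi)|^2\,d\theta\ge0 .\qedhere
\]
\end{proof}

%============================================================
\section{Proof of the estimate in Theorem \ref{thm:main}}\label{sec:estimate}
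%============================================================

Assume that $\kappa(F)\le\sqrt{3/2}$, and rescale so that \eqref{eq:standing} holds. In case (i), we replace $\Sigma$ by its universal cover. In cases (ii) and (iii) we may assume that $\Sigma$ is simply connected.

\begin{proposition}\label{prop:existence}
Every $p\in\Sigma$ is a vertex of a tetrahedron, or the midpoint of a semicircle joining two vertices of a tetrahedron.
\end{proposition}

\begin{proof}[Proof in cases (i) and (ii)]
We use a test map of the kind used by Blagojevi\'c and Ziegler \cite{BZ}. For $p'\in\Sigma$ and unit vectors $u\in T_p$, $v\in T_{p'}$, put
\[
        x_\pm=\exp_p\bigl(\pm\tfrac\pi2u\bigr),\qquad
        y_\pm=\exp_{p'}\bigl(\pm\tfrac\pi2v\bigr),\qquad
        \varphi=\bigl(\dist(x_\pm,y_\pm)-\pi\bigr)\in\RR^4,
\]
where the signs in $\varphi$ are independent. We have $\dist(x_+,x_-)=\dist(y_+,y_-)=\pi$, so it suffices to find a zero of $\varphi$. Suppose there is none.

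Let $\Omega=\mathbb P(T_p)\times\mathbb P(T\Sigma)$. This is a bundle over $\Sigma$ with fiber $\RP^{m-1}\times\RP^{m-1}$. Let $L_1,L_2$ be the tautological line bundles, with classes $w_1,w_2\in H^1(\Omega;\ZZ_2)$. Reversing $u$ or $v$ permutes the entries of $\varphi$. So $\varphi$, taken modulo $\RR(1,1,1,1)$, is a section of $L_1\oplus L_2\oplus(L_1\otimes L_2)$. The mod $2$ Euler class of this bundle is
\[
        \chi=w_1w_2(w_1+w_2).
\]
The zero set of the section is the disjoint union of two closed sets $Z_-$ and $Z_+$, on which the four equal entries are negative and positive, respectively. Accordingly $\chi=\chi_-+\chi_+$, where $\chi_\pm$ vanishes on $\Omega\setminus Z_\pm$. The fiber over $p'=p$ misses $Z_+$. Since $\Sigma$ is connected, $\chi_+$ vanishes on every fiber. Thus
\begin{equation}\label{eq:fiber}
        \chi_-=\chi\quad\text{on every fiber}.
\end{equation}
This class is nonzero, because $m\ge3$.

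In case (i), choose $p'\ne p$ with $F(p')=F(p)$. Then $\dist(p,p')\ge2\pi$ by Lemma~\ref{lem:bow}(a). The fiber over $p'$ misses $Z_-$, which contradicts \eqref{eq:fiber}.

In case (ii), let $0\ne a\in H^q(\Sigma;\ZZ_2)$. By Thom's representability theorem, there is a map from a closed connected $q$-manifold $\Gamma$ to $\Sigma$ that pulls $a$ back to the top class. We pull everything back to $\Gamma$. Let $Y\supset Z_-$ be the open set where all entries of $\varphi$ are negative. On the fourfold cover of $Y$ given by the signs of $u$ and $v$, the broken geodesic $p'y_+x_+p$ varies continuously. Hence $a$ vanishes on this cover.

For classes $w$ and $c$ of degrees $1$ and $k$, put $Q_w(c)=\sum_i\operatorname{Sq}^i(c)\,w^{k-i}$. This is multiplicative in $c$, and $Q_w(w)=0$. If $c$ vanishes on the double cover defined by $w$, then $c$ is a multiple of $w$ by the Gysin sequence, so $Q_w(c)=0$. We apply this twice, noting that $\operatorname{Sq}^ia=0$ on $\Gamma$ for $i>0$:
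\[
        0=Q_{w_1}Q_{w_2}(a)=Q_{w_1}(aw_2^q)=a\chi^q\quad\text{on }Y .
\]
Therefore $a\chi^q\chi_-=0$ on the whole bundle over $\Gamma$. By the Leray--Hirsch theorem and \eqref{eq:fiber}, $\chi^{q+1}=0$ in $\ZZ_2[w_1,w_2]/(w_1^m,w_2^m)$. However,
\[
        \chi^{q+1}=w_1^{2q+2}w_2^{q+1}+(q+1)\,w_1^{2q+1}w_2^{q+2}+\cdots .
\]
The first term is nonzero if $m\ge2q+3$. The second is nonzero if $m=2q+2$ and $q$ is even. This is a contradiction.
\end{proof}

\begin{proof}[Proof in case (iii)]
Property \eqref{eq:star} holds. Otherwise the minimum of $|x-y|$ on $\{\dist\ge\pi\}$ would be less than $2$. It would be attained where $\dist>\pi$, and would give a double normal shorter than $2$.

Next, the cohomology of $\Sigma$ has dimension at least $4$ over some field, which we take to be algebraically closed. If not, the integral homology is free of rank $2$ or $3$. Then $\Sigma$ is homeomorphic to a sphere, by the Poincar\'e conjecture, or is like a projective plane.

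Suppose that $p$ is not a vertex. By \eqref{eq:star} and \eqref{eq:variance}, the six open sets $U_{ij}=\{\dist(x_i,x_j)<\pi\}$ cover $\{p\}\times\Sigma^3$. We use zero-divisors as in \cite{Farber}. For a class $a$ of positive degree, let $a_i$ be its pullback from the $i$-th factor, so $a_1=0$. The $i$-th and $j$-th projections are homotopic on $U_{ij}$, so $a_j-a_i$ vanishes there. Hence every product of six such differences, one for each pair $ij$, is zero.

If there are classes of positive degree with $cba\ne0$, then
\[
        a_2\cdot b_3(a_3-a_2)\cdot c_4(b_4-b_2)(a_4-a_3)
\]
has the nonzero K\"unneth component $\pm a\otimes ba\otimes cba$. So all triple products vanish. By Poincar\'e duality, a nonzero product of two classes of positive degree then has degree $m$.

We claim that there is a class $a\ne0$ with $0<\deg a<m$ and $a^2=0$. Any such class of degree other than $m/2$ has square zero. If there is none, then $\dim H^{m/2}\ge2$, and the quadratic form $a\mapsto a^2$ has a nontrivial zero. Now choose $b$ with $0\ne ab\in H^m$. Then
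\[
        a_2(a_3-a_2)(a_4-a_3)\cdot b_3b_4(b_2-b_4)=\pm\,ab\otimes ab\otimes ab\ne0,
\]
a contradiction.
\end{proof}

The vertices of a tetrahedron lie on the boundary sphere. A semicircle between two of them has initial velocity orthogonal to both position vectors, so it lies on that sphere too. Hence Proposition~\ref{prop:existence} gives
\[
        |F|^2\equiv\tfrac32 .
\]
By Lemma~\ref{lem:type}, $\Sigma$ contains a semicircle, so the rescaled immersion has $\kappa=1$. This proves the estimate.

%============================================================
\section{Proof of the rigidity in Theorem \ref{thm:main}}\label{sec:rigidity}
%============================================================

We keep the setting of Section~\ref{sec:estimate}. Thus $\Sigma$ is simply connected and $|F|^2\equiv3/2$. Call a tetrahedron \emph{full} if \eqref{eq:star} holds or if all $e_{ij}\ge2$. For a full tetrahedron, all six spheres $S(x_i,x_j)$ are defined.

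\subsection{Reduction to full tetrahedra}

\begin{proposition}\label{prop:thin}
If there is no full tetrahedron, then the original manifold is not simply connected, and the original immersion is the Veronese embedding of $\RP^3$ or covers \eqref{eq:cylinder}.
\end{proposition}

\begin{proof}
Let $m=3$. Then we are in case (i). If the fundamental group is finite, the manifold is a spherical space form by Perelman's theorem. By \cite[Corollary~1.5]{ChowWanThree}, the only immersion of a non-simply connected spherical three-space form with $\kappa\le\sqrt{3/2}$ is the Veronese embedding of $\RP^3$. If the group is infinite, then $\Sigma=\Sigma_0\times\RR$ by Lemma~\ref{lem:sec} and the splitting theorem.

Let $m\ge4$. Every tetrahedron has some $e_{ij}=1$. By Lemma~\ref{lem:type} we have $n=1$ and, after relabeling, $e_{12}=e_{34}=m-1$. So $S(x_1,x_2)$ and $S(x_3,x_4)$ are compact totally geodesic hypersurfaces, and each separates $\Sigma$. The function $\inner{x_1+x_2}{\cdot}$ equals $1$ on the first and $-1$ on the second. It is strictly monotone along the semicircles from $x_1,x_2$ to $x_3,x_4$, so these lie in the region between the hypersurfaces.

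A complete connected manifold with $\operatorname{Ric}\ge0$ and compact, disconnected, minimal boundary is a Riemannian product with an interval \cite{Kasue}. By Proposition~\ref{prop:existence}, every point of $\Sigma$ therefore lies in a closed region isometric to $S^{m-1}\times[0,l]$. Hence $\Sigma$ is locally symmetric, and again $\Sigma=\Sigma_0\times\RR$.

Apply Lemma~\ref{lem:sec} to the planes containing $\partial_t$. For unit $w$ tangent to $\Sigma_0$, the vector $A(w,w)$ has length one and does not depend on $w$. So each slice is a round sphere of radius one:
\[
        F(u,t)=z(t)+\Phi(t)u,\qquad u\in S^{m-1},\qquad \Phi^T\Phi=1 .
\]
The same lemma gives $F_{tt}-\Phi u=-\frac43F$, so $z''=-\frac43z$ and $\Phi''=-\frac13\Phi$. With $\tau=t/\sqrt3$,
\[
        F=z_0\cos2\tau+z_1\sin2\tau+(\Phi_0\cos\tau+\Phi_1\sin\tau)u .
\]
From $|F|^2=3/2$ we get $\Phi^Tz=0$ and $|z|^2=1/2$. Since $F_t$ is orthogonal to the slices, the skew matrix $\Phi^T\Phi'$ vanishes. These identities hold for all $t$. Hence $\sqrt2z_0$, $\sqrt2z_1$ and the columns of $\Phi_0,\Phi_1$ are orthonormal. This is \eqref{eq:cylinder}, rescaled.
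\end{proof}

From now on we fix a full tetrahedron. Let $\calT$ be the set of all tetrahedra with the same $n$ and the same unordered triple $d_{12},d_{13},d_{14}$. It is closed in $\Sigma^4$, and its members are full.

\subsection{Moving a tetrahedron}

\begin{lemma}\label{lem:moves}
Let $(x_1,x_2,x_3,x_4)\in\calT$.
\begin{enumerate}[label=(\alph*)]
\item \emph{(Rotation.)} Move $x_1$ along the great circle of $S(x_1,x_2)$ in a direction of $D_{12}$, keep $x_2$ antipodal to it, and fix $x_3,x_4$. The quadruple stays in $\calT$.
\item \emph{(Translation.)} Let $(v_2,v_3,v_4)$ be a relation of unit vectors at $x_1$, spanning $\sigma$. Then $\phi=\exp_{x_1}|_\sigma$ is a totally geodesic isometric immersion, and for all $\xi\in\sigma$,
\[
        \bigl(\phi(\xi),\ \phi(\xi+\pi v_2),\ \phi(\xi+\pi v_3),\ \phi(\xi+\pi v_4)\bigr)\in\calT .
\]
If $\xi\in\RR v_2$, the first two points lie in $S(x_1,x_2)$ and the last two in $S(x_3,x_4)$.
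\item $E_{ij}\cap R_i=E_{ij}\cap R_j$, and hence $D_{ij}=D_{ji}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is contained in Lemma~\ref{lem:type}.

For (b), note that the geodesics with velocities $\pm v_a$ are minimizing up to time $\pi$ and end at $x_a$. Two consecutive ones make the angle $\pi/3$, and their ends are at distance $\pi$. This is the equality case of Toponogov's hinge comparison for $\sec\ge0$. In that case the exponential map sends the Euclidean triangle spanned by the hinge isometrically onto a totally geodesic triangle \cite[Ch.~2]{CheegerEbin}. So $\phi$ is isometric and totally geodesic on the hexagon with vertices $\pm\pi v_a$.

From the vertex $\pi v_3$, the segments of length $\pi$ in the directions $-v_3,v_4,v_2$ are mapped to geodesics from $x_3$ to $x_1,x_2,x_4$. Thus $d\phi$ at $\pi v_3$ sends $v_3,v_4,v_2$ to a relation at $x_3$. This proves (c). It also shows that the construction can be repeated at each vertex of the hexagon, and so at every point of the lattice $\Lambda=\pi(\ZZ v_2+\ZZ v_3)$. A totally geodesic map is determined by its $1$-jet at a point, and $\sigma$ is simply connected. So the pieces fit together, and $\phi$ is isometric and totally geodesic on all of $\sigma$.

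At $2\pi v_2$, the map $\phi$ takes the value $x_1$, and $d\phi$ sends $(v_2,v_3,v_4)$ to a relation. Its first entry is $v_2$, because $\phi(\RR v_2)$ is a circle of length $2\pi$. So it is the original relation. The same holds at $2\pi v_3$, and therefore $\phi$ is $2\Lambda$-periodic. Any two of the four displayed arguments differ by some $\pi v_a$ modulo $2\Lambda$, so their images are at distance $\pi$. The tetrahedron they form lies in $\calT$ by continuity. The last assertion of (b) holds because $d\phi(v_2)\in E_{34}$ at $\pi v_3$.
\end{proof}

An \emph{opposite pair} is a pair of spheres $S=S(x_1,x_2)$, $S'=S(x_3,x_4)$ coming from a member of $\calT$. Their images are the unit spheres of affine subspaces $z+V$ and $-z+V'$, centered at $\pm z$. Here $|z|^2=1/2$, $z$ is orthogonal to $V$ and $V'$, and $\dim V=\dim V'$. A bar denotes the antipode in $S$ or $S'$.

\begin{lemma}\label{lem:opposite}
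Every point of $\Sigma$ is a vertex of a member of $\calT$. For an opposite pair, $V\perp V'$. For every $x\in S$, the space $V'\cap N_x$ has dimension $d_{12}+1$. A point $y\in S'$ forms a tight pair with $x$ if and only if $y+z\in V'\cap N_x$, and then $(x,\bar x,y,\bar y)\in\calT$.
\end{lemma}

\begin{proof}
We use the following observation twice. Let $C$ be a nonempty closed subset of a complete connected manifold. Suppose that through each point of $C$ there pass smooth curves in $C$ whose velocities span the tangent space. Then $C$ is everything, since a shortest geodesic from an outside point to $C$ would be orthogonal to all these curves.

First let $C$ be the set of $x\in S$ such that $(x,\bar x,y,\bar y)\in\calT$ for some $y\in S'$. Rotations supply the directions $D_{12}$, and translations supply $E_{12}\cap R_1$. So $C=S$. Next let $C$ be the set of all vertices. It contains the three spheres through each vertex, and their tangent spaces span. So $C=\Sigma$.

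Now let $(x_1,x_2,x_3,x_4)=(x,\bar x,y,\bar y)$. Then
\[
        V'=\RR(y+z)\oplus D_{34}\oplus(E_{34}\cap R_3).
\]
The vector $x-z$ is normal at $y$ and orthogonal to $y+z$. Since $x\in S$ is arbitrary, $V\perp V'$.

By rotation, each unit vector $k$ in the sum of the first two summands gives a member $(x,\bar x,-z+k,-z-k)$ of $\calT$. In particular $k\in N_x$. Let $k$ be a unit vector in the third summand. By Lemma~\ref{lem:moves}(b) at $x_3$, the point $-z+k$ is the midpoint of the side opposite to $x$ in a flat equilateral triangle of side $\pi$. Its distance from $x$ is less than $\pi$, so the chord is not normal at $x$, by Lemma~\ref{lem:bow}(b). Hence $k\notin N_x$. Thus $V'\cap N_x=\RR(y+z)\oplus D_{34}$, and the remaining assertions follow.
\end{proof}

\subsection{The quadrics containing the immersion}

\begin{lemma}\label{lem:join}
For every opposite pair, each point of $\Sigma$ lies on a semicircle from $S$ to $S'$. In particular, $\Sigma$ is compact.
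\end{lemma}

\begin{proof}
By Proposition~\ref{prop:vertex}, the normal space of $S$ in $\Sigma$ at $x$ is $W_x\oplus K_x$, where $W_x$ and $K_x$ are the eigenspaces of $P_{x\bar x}$ for $\frac23$ and $1$. For each tetrahedron $(x,\bar x,y,\bar y)$ we have $K_x=D_{13}\oplus D_{14}$.

Suppose that $d_{13}=d_{14}=0$. Then each point of $\Sigma$ is $\exp_xw$ for some $x\in S$ and $w\in W_x$. So it lies in a surface $\phi(\sigma)$ from Lemma~\ref{lem:moves}(b). The lines parallel to $v_3$ cover $\sigma$, and each is mapped onto two semicircles from $S$ to $S'$.

Otherwise we may assume $d_{13}>0$, and then $d_{12}=d_{14}$. The spheres $S,S'$ have codimension $n+d_{13}+d_{14}\ge2$. Let $\mathcal S$ be the set of triples $(x,y,v)$, where $(x,y)\in S\times S'$ is tight, $\dim E_{xy}=e_{13}$, and $v\in E_{xy}$ is a unit vector. By Lemma~\ref{lem:opposite} and the spectral gap, $\mathcal S$ is a closed smooth manifold of dimension
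\[
        e_{12}+d_{12}+e_{13}-1=2n+d_{12}+d_{13}+d_{14}-1=m-1 .
\]
Let $\nu$ send $(x,y,v)$ to the normalized projection of $v$ to $W_x\oplus K_x$. This maps $\mathcal S$ to the unit normal bundle of $S$, which is connected.

Write $v=v'+v''$ with $v'\in D_{13}$ and $v''\in E_{13}\cap R_1$. The $K_x$-part of $v$ is $v'$. If $v'\ne0$, its direction determines $y=\exp_x(\pi v'/|v'|)$. The projection $E_{13}\cap R_1\to W_x$ is injective, so $\nu(x,y,v)$ then determines $v$ as well. Thus $\nu$ is injective over the open set of unit normals outside $W_x$, and the preimage of this set is nonempty. By invariance of domain and Sard's theorem, $\nu$ has degree one mod $2$.

Suppose that $p$ lies on none of the semicircles. Choose a path to $p$ that leaves $S$ normally, does not return to $S$, and avoids $S'$. Consider the cycles $(x,y,v)\mapsto\exp_x(\theta v)$ for $0<\theta\le\pi$. They avoid both ends of the path, so their mod $2$ intersection number with it is constant. For small $\theta$ it equals $\deg\nu=1$. For $\theta=\pi$ the cycle lies in $S'$, so it equals $0$. This is a contradiction.
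\end{proof}

\begin{proposition}\label{prop:quadric}
For every opposite pair, the operator $L=\Pi_V-\Pi_{V'}$ satisfies
\begin{equation}\label{eq:quadric}
        \inner{Lp}{p}=2\inner zp\qquad\text{for all }p\in\Sigma .
\end{equation}
\end{proposition}

\begin{proof}
Let $p$ lie on a semicircle from $x_1=z+u$ to $x_3=-z+u'$ with initial velocity $v$. Then
\begin{equation}\label{eq:join}
        p=z\cos\theta+\frac{1+\cos\theta}2\,u+\frac{1-\cos\theta}2\,u'+v\sin\theta ,
\end{equation}
and $v$ is orthogonal to $z,u,u'$. Hence
\[
        \inner{Lp}p-2\inner zp=\bigl(|\Pi_{E_{12}}v|^2-|\Pi_{E_{34}}v|^2\bigr)\sin^2\theta .
\]
By Proposition~\ref{prop:vertex}, $|\Pi_{E_{12}}v|$ is half the length of the component of $v$ in $E_{13}\cap R_1$. Likewise, $|\Pi_{E_{34}}v|$ is half the length of its component in $E_{13}\cap R_3$. These agree by Lemma~\ref{lem:moves}(c).
\end{proof}

\subsection{Identification with the cubic models}

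Let $\calV$ be the linear span of $F(\Sigma)$. A vertex $x_1$ is the sum of the three centers $z_a=(x_1+x_a)/2$. So the centers of opposite pairs span $\calV$.

\begin{proposition}\label{prop:product}
There is a harmonic cubic form on $\calV$ whose product satisfies $z\xi=\frac12L\xi$ for every opposite pair and every $\xi\in\calV$. Moreover, $p^2=p$ for all $p\in\Sigma$.
\end{proposition}

\begin{proof}
Take two opposite pairs, with data $(z,L)$ and $(\hat z,\hat V,\hat V',\hat L)$. Apply \eqref{eq:quadric} to the points $\hat z\pm u$, for unit $u\in\hat V$, and subtract. This gives $\inner{L\hat z}{u}=\inner zu$. In the same way, $\inner{L\hat z}{u'}=-\inner z{u'}$ for $u'\in\hat V'$. So $\hat Lz$ is the orthogonal projection of $L\hat z$ to $\hat V\oplus\hat V'$, and $|\hat Lz|\le|L\hat z|$. By symmetry the norms are equal. Therefore
\[
        L\hat z=\hat Lz .
\]
It follows that every linear relation among centers also holds among their operators. So $z\mapsto\frac12L$ extends linearly to $\calV$ and defines a commutative product. Each $L$ is symmetric and trace-free, so the product comes from a harmonic cubic form. Finally, \eqref{eq:quadric} says that $\inner z{p^2}=\inner zp$ for all centers $z$.
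\end{proof}

Fix an opposite pair, and let $\calV_0$ be the orthogonal complement of $\RR z\oplus V\oplus V'$ in $\calV$. For $u\in V$ and $u'\in V'$,
\begin{equation}\label{eq:rules}
\begin{gathered}
        z^2=0,\qquad zu=\tfrac12u,\qquad zu'=-\tfrac12u',\qquad z\calV_0=0,\\
        u^2=|u|^2z,\qquad u'^2=-|u'|^2z,\qquad uu'\in\calV_0 .
\end{gathered}
\end{equation}
The first line is the definition of the product. The squares in the second line are obtained from $p^2=p$ on $S$ and $S'$. The last statement follows from the symmetry of $\inner{ab}{c}$.

\begin{lemma}\label{lem:quintic}
If $u\in V$, $u'\in V'$ and $r=uu'$, then $\inner u{r^2}=\inner{u'}{r^2}=0$.
\end{lemma}

\begin{proof}
By symmetry and homogeneity it suffices to prove $\inner u{r^2}=0$ for $|u|=1$. Let $x=z+u$, and choose a tetrahedron $(x,\bar x,y,\bar y)$. Differentiate \eqref{eq:quadric} twice along a geodesic through $x$. Since $Lx-z=-\bar x$, we get $\inner{L\xi}\xi=\inner{(P_{12}-1)\xi}\xi$ for $\xi\in T_x$. Hence
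\begin{equation}\label{eq:compression}
        \Pi_{T_x}\Pi_{V'}\xi=\tfrac13\Pi_{W_{12}}\xi\qquad(\xi\in T_x).
\end{equation}
In particular $V'=(V'\cap N_x)\oplus\Pi_{V'}W_{12}$.

If $k\in V'\cap N_x$ is a unit vector, then $(u+k)/2$ is a center by Lemma~\ref{lem:opposite}. Its square vanishes, so $uk=0$. We may therefore assume that $u'=\Pi_{V'}w_2$ for a unit vector $w_2\in W_{12}$.

Let $\sigma$ be the hexagonal plane containing $w_2$. Complete $w_2$ to unit vectors $w_a\in\sigma\cap W_{1a}$ with $\sum_aw_a=0$. Let $z_a,V_a,V_a'$ be the data of the opposite pair whose first sphere is $S(x_1,x_a)$. By \eqref{eq:compression},
\[
        w_a':=\Pi_{V_a'}w_a=\tfrac13w_a+\eta_a,\qquad \eta_a\in N_x,\qquad|\eta_a|^2=\tfrac29 .
\]
Differentiating $p^2=p$ gives $2x\xi=\xi$ on $T_x$. Since $x=\sum_az_a$, for $\xi\in\sigma$ this reads
\[
        \xi=\tfrac32\xi-\sum_a\inner\xi{w_a}w_a' .
\]
Taking normal parts shows that the three $\eta_a$ equal a single vector $\eta$. We have $\eta\perp V_a$ and $\Pi_{V_a'}\eta=\frac23w_a'$. So $2x\eta=-\frac23\sum_aw_a'=-2\eta$. Consequently
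\[
        r=xw_2'-zw_2'=\bigl(\tfrac16w_2-\eta\bigr)+\tfrac12w_2'=\tfrac13w_2-\tfrac12\eta .
\]
Since $zr=0$, we obtain
\[
        \inner u{r^2}=\inner{xr}r=\tfrac12\cdot\tfrac19-\tfrac14\cdot\tfrac29=0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:normal-form}
Every $\xi\in\calV$ lies in $\RR z\oplus V\oplus V'$ for some opposite pair.
\end{lemma}

\begin{proof}
Since $\calT$ is compact, we can choose an opposite pair that maximizes $\inner\xi z$. Then $\xi$ is orthogonal to the velocity $\dot z$ of every curve of centers through $z$. By \eqref{eq:join}, $\calV_0$ is spanned by the projections of the spaces $W_x\oplus K_x$, $x\in S$. It suffices to show that these projections are spanned by such velocities.

Take a tetrahedron $(x,\bar x,y,\bar y)$. A rotation in a direction $v$ of $D_{13}$ or $D_{14}$ fixes $\bar x$, so it has $\dot z=v/2$. This accounts for $K_x$.

Now translate in a unit direction $w\in W_x$, and let $w_0$ be the projection of $w$ to $\calV_0$. By \eqref{eq:compression}, $|w_0|^2=\frac23$. Differentiating $z^2=0$ and $|z|^2=\frac12$ gives $\dot z\in\calV_0$. The center stays normal at the moving point $x$, so
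\[
        \inner{\dot z}{w_0}=\inner{\dot z}w=-\inner z{A(w,w)}=\tfrac23 .
\]
The point $\bar x$ moves at unit speed, so $|2\dot z-w|=1$, which gives $|\dot z|^2=\frac23$. Hence $\dot z=w_0$.
\end{proof}

\begin{proof}[Completion of proof of Theorem \ref{thm:main}]
By Lemma~\ref{lem:normal-form}, write a given $\xi\in\calV$ as $az+u+u'$. Put
\[
        b=|u|^2-|u'|^2,\qquad r=uu',\qquad \psi=bz+a(u-u').
\]
The rules \eqref{eq:rules} give
\[
        \xi^2=\psi+2r,\qquad
        \psi^2=a^2bz+ab(u+u')-2a^2r,\qquad
        \inner{\xi\psi}r=0 .
\]
Thus $\inner{\xi^2}\xi=\frac32ab$. By Lemma~\ref{lem:quintic}, $\inner\xi{r^2}=0$, and so
\[
        \inner{\xi^3}{\xi^2}=\inner\xi{\psi^2}+4\inner{\xi\psi}r+4\inner\xi{r^2}
        =ab\,|\xi|^2=\tfrac23|\xi|^2\inner{\xi^2}\xi .
\]
This is \eqref{eq:hsiang}, so the cubic form is a Hsiang cubic.

If $\xi^2=\xi\ne0$, then $a=b$, $au=u$ and $au'=-u'$. So $\xi$ lies in $F(S)$ or $F(S')$. Hence $F(\Sigma)$ is the whole set of nonzero idempotents, which is the rescaled crest by Proposition~\ref{prop:crest}. A surjective immersion between closed connected manifolds is a covering map. By \eqref{eq:join}, $\inner zp=\frac12$ holds only for $p\in S$, and $F$ is injective on $S$. So the covering has one sheet. In particular, the original manifold was already simply connected.

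Together with Proposition~\ref{prop:thin}, this proves the assertions about the equality case. Conversely, a covering of a crest has $\kappa\le\sqrt{3/2}$ by Proposition~\ref{prop:crest}.
\end{proof}

\begin{proof}[Completion of proof of Corollary \ref{cor:values}]
A minimizer for $\CP^3$ or $\HP^3$ embeds it as a crest, so \eqref{eq:star} holds after rescaling. Suppose that $|x-y|>2$ for some pair. By \eqref{eq:variance}, any two points at distance at least $\pi$ from both $x$ and $y$ are less than $\pi$ apart. Then three open balls of radius $\pi$ cover the manifold. They are contractible, which contradicts the existence of a nonzero triple cup product.

So all chords are at most $2$, and by Lemma~\ref{lem:bow}(a) all geodesics are circles of radius one. A closed submanifold with this property is a round sphere or a Veronese projective space \cite{Sakamoto}.
\end{proof}

\end{document}
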